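\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

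\title[Long-time tails for non-gradient lattice gases]{Long-time tails and approximation of the diffusion matrix for non-gradient lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}
\small
\noindent{\bf Abstract.}
We determine the rate of decay of the total current correlation function, that is, of the integrand in the Green--Kubo formula, for non-gradient exclusion processes which are reversible for the Bernoulli measures. In every dimension $d\ge1$ and at every density, this function equals $(K+o(1))\,t^{-d/2-2}$ for some $K\ge0$. If the rates are invariant under reflection through a point, it equals $(K+o(1))\,t^{-d-3}$. Both exponents are attained. It follows that the corrector equation has a square integrable solution, and that the periodic approximation of the diffusion matrix on a torus of side $N$ has error $O(N^{-d-2})$, respectively $O(N^{-2d-4})$. The proof uses the dyadic resolvent approximations of Gloria and Mourrat as a renormalization scheme for the spectral measure of the current.

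\vspace{10pt}
\noindent{\bf Keywords:} non-gradient lattice gas, Green--Kubo formula, long-time tail, spectral measure, quantitative homogenization.

\vspace{6pt}
\noindent{\bf 2020 Mathematics Subject Classification:} 60K35, 82C22, 35B27.
\end{minipage}
\end{center}

\bigskip

\section{Introduction}

\noindent We consider a lattice gas on $\Z^d$, $d\ge1$. Each site holds at most one particle, and the occupation numbers $\eta_x,\eta_y$ at the two ends of an edge are exchanged at a rate which depends on the surrounding configuration. The rates are translation invariant, of finite range, bounded above and below by positive constants, and independent of $\eta_x$ and $\eta_y$. The Bernoulli product measures are then reversible. We fix one of them, of density $\rho\in(0,1)$, and write $\la\cdot\ra$ for its expectation.

\medskip
\noindent On large scales the density solves a nonlinear diffusion equation. This was proved in \cite{FUY} by the non-gradient method of Varadhan \cite{Va} and Quastel \cite{Qu}. The diffusion matrix $D=D(\rho)$ is in general not explicit. Let $c_i$ be the rate of the edge $\{0,\ee_i\}$, let $\chi=\rho(1-\rho)$, and let
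\begin{equation}\label{eq:current}
\fd=\chi^{-1/2}\sum_{i=1}^d\xi_i\,c_i(\eta)(\eta_0-\eta_{\ee_i})
\end{equation}
be the normalized current in the direction $\xi\in\R^d$. With $T_t$ the semigroup and $\tau_x$ the translations, the Green--Kubo formula \cite[Part II, Section 2.2]{Sp} reads
\begin{equation}\label{eq:GK}
\xi\cdot D\xi=\sum_{i=1}^d\xi_i^2\la c_i\ra-\int_0^\infty\cC(t)\dd t,
\qquad
\cC(t):=\sum_{x\in\Z^d}\la\tau_x\fd\;T_t\fd\ra .
\end{equation}
For gradient models $\cC$ vanishes. For the others, its decay determines how well $D$ can be computed from finite times or finite volumes.

\medskip
\noindent Reversibility shows that $\cC$ is integrable, but gives no rate. Long-time tails of current correlations in diffusive systems have been studied heuristically by mode-coupling theory, see \cite{vB}. For the related self-diffusion matrix, Landim, Olla and Varadhan \cite{LOV} proved that finite-volume approximations converge, again without a rate. Giunti, Gu and Mourrat \cite{GGM} obtained an algebraic rate for the bulk diffusion matrix of a class of particle systems in continuous space, and put forward the problem of making such estimates sharp. For the present model, Funaki, Gu and Wang \cite{FGW} proved that local functions of range $\ell$ approximate the variational formula for $D$ with an error
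\begin{equation}\label{eq:known}
O(\ell^{-\alpha})\qquad\text{for some unspecified }\alpha>0 .
\end{equation}
Building on this, Gu and Yang \cite{GY} identified the term of order $t^{-d/2}$ in the variance of $T_tf$ for a local function $f$, with a remainder smaller by an unspecified power of $t$; see \cite{GYZ} for an application. Earlier results on relaxation include \cite{BZ,JLQY}. For the current, the term of order $t^{-d/2}$ vanishes, and \eqref{eq:GK} also contains a sum over translations. To our knowledge, the order of decay of $\cC$ was not known in any dimension.

\bigskip
\noindent In this paper we determine that order. Set
\begin{equation}\label{eq:beta}
\beta=\left|
\begin{array}{ll}
d/2+2&\text{for general rates},\\
d+3&\text{for rates invariant under }x\mapsto-x.
\end{array}\right.
\end{equation}
We prove that $t^\beta\cC(t)$ has a finite limit, and that in each of the two classes there are rates for which the limit is positive (Theorem~\ref{th:main}). As a consequence, \eqref{eq:known} holds with
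$$
\alpha=2\beta-2=\left|
\begin{array}{ll}
d+2&\text{for general rates},\\
2d+4&\text{for rates invariant under }x\mapsto-x,
\end{array}\right.
$$
and the same exponent bounds the error of the periodic approximation of $D$ (Theorem~\ref{th:error}). These errors are much smaller than the inverse of the volume.

\medskip
\noindent Our starting point is the work of Gloria and Mourrat \cite{GM} on random conductances. They express the homogenized coefficients through the spectral measure of the generator $-\cL$ projected on the local drift, and build approximations from products of resolvents at the dyadic parameters $\mu,2\mu,4\mu,\dots$ They show that the edge of the spectral measure controls the error of these approximations, and conversely. (The optimal bound on the edge for that model was later obtained in \cite{GNO}.) In \cite{GM} the number of factors is fixed. We let it grow, and study the sequence
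\begin{equation}\label{eq:intro-rec}
u_0=\fd,\qquad u_k=\mu_k(\mu_k+\cL)^{-1}u_{k-1},\qquad\mu_k=2^{-k}.
\end{equation}
The size of $u_k$ bounds the spectral mass of $[0,\mu_k]$. We show that $u_k$ lives on the length scale $\mu_k^{-1/2}$, and that its size is governed by finitely many polynomial moments of its chaos expansion. These moments obey a triangular linear recursion, up to an error which is bounded by the systematic error of the simplest approximation in \cite{GM}. The two directions of the correspondence in \cite{GM} now feed each other. The systematic error tends to zero, which gives a first bound on the edge. That bound makes the errors in the recursion summable, which gives the exact exponent.

\medskip
\noindent The values \eqref{eq:beta} come from counting. A moment of degree $q$ in the chaos of order $n$ is associated with the exponent $q+(n-1)d/2$. The moments of degree $0$ vanish because the current has mean zero at every density. There are no moments of degree $1$, because the polynomials must be symmetric and translation invariant. The first remaining pair is $(n,q)=(2,2)$. Under reflection symmetry only odd $q$ survive, and the first pair is $(3,3)$.

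\medskip
\noindent Several other ingredients are borrowed. Chaos expansions are a standard tool for exclusion processes, see \cite{LY,LOV}. Our weighted estimate is of Agmon--Davies type, and plays the role of the cutoff estimate of \cite{JLQY}. The use of compactness at each scale goes back to Avellaneda and Lin \cite{AL}. Reducing long-time asymptotics to finitely many moments in self-similar variables is familiar for parabolic equations \cite{BKL,GW}. Lemma~\ref{lem:moment} is a quantitative form of Tartar's method of oscillating test functions. We do not use the results of \cite{GGM,FGW,GY}.

\medskip
\noindent Some questions remain. The proof needs product measures, and we say nothing about interacting Gibbs measures. We do not characterize the rates for which the amplitude vanishes. Finally, the exponents are shown to be optimal for $\cC$, whereas for the finite-volume errors we only prove upper bounds.

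\bigskip
\noindent Section~\ref{sec:spec} introduces the spectral representation and states the results. Section~\ref{sec:edge} analyzes the sequence \eqref{eq:intro-rec} and proves Theorem~\ref{th:main}. Section~\ref{sec:error} deduces the error estimates. The recursion for the moments is proved in Appendix~\ref{app}.

\bigskip
\noindent Throughout the paper:
\begin{itemize}
\item $(\ee_1,\dots,\ee_d)$ is the canonical basis, and $|x|$ is the $\ell^1$ norm on $\Z^d$;
\item $A,B,X$ are finite subsets of $\Z^d$, and $[A]$ is the class of $A$ modulo translations;
\item $\cN(A)=|A|$ is the cardinality of $A$, and $h(A)=\sum_{i=1}^d\max_{x,y\in A}(x_i-y_i)$;
\item $\lesssim$, $O(\cdot)$ and $C$ involve constants which depend only on $d$, $\rho$, $\xi$, the parameters $r,\Lambda$ of Definition~\ref{def:rates}, and the polynomial under consideration if there is one.
\end{itemize}

\section{Spectral representation and main results}\label{sec:spec}

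\subsection{Notation and preliminaries}

Let $b_i=\{0,\ee_i\}$, and let $\sigma_i$ be the transposition of $0$ and $\ee_i$. It acts on sets, on configurations and on functions.

\begin{defi}[rates]\label{def:rates}
Fix an integer $r\ge1$ and $\Lambda\ge1$, and let $\Box=\{-r,\dots,r\}^d$. The \emph{rates} are functions $c_1,\dots,c_d:\{0,1\}^{\Z^d}\to[\Lambda^{-1},\Lambda]$ such that $c_i$ depends only on the sites of $\Box\setminus b_i$. The exchange across $\{x,x+\ee_i\}$ occurs at rate $c_i(\eta_{x+\cdot})$. The rates are \emph{symmetric} if $c_i(\eta_{\ee_i-\cdot})=c_i(\eta)$ for all $i$ and $\eta$.
\end{defi}

\noindent The functions $\psi_A=\prod_{x\in A}\chi^{-1/2}(\eta_x-\rho)$ form an orthonormal basis of $L^2$. We work with coefficients in this basis.

\begin{defi}[functions and fields]
The Hilbert space $\cH$ consists of the translation invariant functions $u$ on finite sets which vanish for $|A|\le1$ and satisfy $\|u\|^2:=\sum_{[A]}u(A)^2<\infty$. Its scalar product is $\la u,v\ra$. We call $u$ \emph{finitely supported} if it vanishes outside finitely many classes.

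A \emph{field} is a family $F=(F_i)_{i\le d}$ of functions on finite sets such that $F_i(A)=0$ unless $|A\cap b_i|=1$. We set
$$
(F,G)=\frac12\sum_i\sum_AF_i(A)G_i(A),\qquad\|F\|^2=(F,F).
$$
The gradient of $u$ is the field $\nabla_iu(A)=u(\sigma_iA)-u(A)$.
\end{defi}

\noindent Gradients are \emph{antisymmetric}, meaning that $F_i\circ\sigma_i=-F_i$. For two antisymmetric fields, $(F,G)$ is the sum of $F_i(A)G_i(A)$ over the pairs $(i,A)$ with $A\cap b_i=\{0\}$. These pairs index the edges of the graph of classes, in which two classes are joined when one point makes a nearest-neighbor jump. A class with $n$ points has at most $2dn$ edges, so that
\begin{equation}\label{eq:gradN}
\|\nabla u\|\lesssim\|\cN^{1/2}u\|.
\end{equation}
The rates act on fields through the matrices $c_i(A,A')=\la\psi_Ac_i\psi_{A'}\ra$. Such an entry vanishes unless $A$ and $A'$ agree outside $\Box\setminus b_i$, and then it depends only on $A\cap\Box$ and $A'\cap\Box$. The resulting operator $c$ is symmetric, preserves antisymmetry, and satisfies $\Lambda^{-1}\le c\le\Lambda$. We let $\cL$ be the self-adjoint operator on $\cH$ associated with the closed form
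$$
\cE(u,v)=(\nabla u,c\nabla v),\qquad\text{with domain }\{u\in\cH:\|\nabla u\|<\infty\}.
$$
Finitely supported functions are dense in this domain: truncate $|A|$, then use \eqref{eq:gradN}.

\medskip
\noindent A local function $f(\eta)$ is identified with the element $A\mapsto\sum_x\la f\psi_{A+x}\ra$, $|A|\ge2$, of $\cH$. This is the usual space of extensive observables \cite[Part II, Sections 2.2 and 7.1]{Sp}, from which the conserved density ($|A|=1$) has been removed. The semigroup $T_t$ induces a self-adjoint semigroup on it, whose generator equals $-\cL$ on local functions. That semigroup is $e^{-t\cL}$. Indeed, $\cL$ preserves finite supports and raises $|A|$ by at most $|\Box|$. By \eqref{eq:gradN}, finitely supported functions are therefore analytic vectors, and they form a core by Nelson's theorem \cite[Theorem X.39]{RS}.

\medskip
\noindent Let $\omega^j$ be the field $\omega^j_i=\delta_{ij}(\one_{A=\{0\}}-\one_{A=\{\ee_i\}})$, and let $\omega=\sum_j\xi_j\omega^j$. The current \eqref{eq:current} has no component along the density, and it is the finitely supported element of $\cH$ given by
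\begin{equation}\label{eq:d-weak}
\la\fd,v\ra=-(c\,\omega,\nabla v).
\end{equation}
We write $\fd^j$ for the current in the direction $\ee_j$.

\subsection{Spectral measure and approximations of the diffusion matrix}

For $f\in\cH$, let $e_f$ be the spectral measure of $\cL$ projected on $f$. Then $\cC(t)=\int e^{-t\lambda}\dd e_\fd(\lambda)$. The variational formula for $D$ takes the form
\begin{equation}\label{eq:var}
\xi\cdot D\xi=\inf_u\cI(u)=(\omega,c\,\omega)-\int\frac1\lambda\dd e_\fd(\lambda),
\qquad\cI(u):=\big(\omega+\nabla u,c(\omega+\nabla u)\big),
\end{equation}
where $u$ ranges over local functions. The second equality follows from \eqref{eq:d-weak}. The integral is finite since $\cI\ge0$, and $D\ge\Lambda^{-1}$ since $(\omega,\nabla u)=0$.

Following \cite{GM}, we define for $\mu>0$ and $k\ge1$ the approximation $D_{\mu,k}$ by
\begin{equation}\label{eq:Dmuk}
\xi\cdot(D_{\mu,k}-D)\xi=\int\frac{\pi_k(\lambda/\mu)^2}{\lambda}\dd e_\fd(\lambda),
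\qquad\pi_k(x):=\prod_{i=0}^{k-1}\frac1{1+2^{-i}x}.
\end{equation}
It can be computed from the modified correctors $\phi_\nu=(\nu+\cL)^{-1}\fd$ with $\nu=\mu,\dots,2^{k-1}\mu$ \cite[Section 2]{GM}. In particular $\xi\cdot D_{\nu,1}\xi=\cI(\phi_\nu)$. We measure the systematic error of this simplest approximation by
\begin{equation}\label{eq:s}
s(\nu)^2:=\operatorname{tr}(D_{\nu,1}-D)=\sum_{j=1}^d\int\frac{\nu^2}{\lambda(\nu+\lambda)^2}\dd e_{\fd^j}(\lambda).
\end{equation}

\begin{theo}\label{th:main}
Let $d\ge1$, $\rho\in(0,1)$, and let the rates be as in Definition~\ref{def:rates}. Let $\beta=d/2+2$, or $\beta=d+3$ if the rates are symmetric.
\begin{enumerate}
\item We have $e_\fd([0,\mu])\lesssim\mu^\beta$ and $0\le\cC(t)\lesssim t^{-\beta}$ for all $\mu,t>0$.
\item There exists $\kappa\ge0$ such that
$$
\lim_{\mu\to0}\mu^{-\beta}e_\fd([0,\mu])=\kappa,\qquad\lim_{t\to\infty}t^\beta\cC(t)=\Gamma(\beta+1)\,\kappa .
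$$
\item For every $d$ and $\rho$, and for each of the two values of $\beta$, there are rates in the corresponding class and a direction $\xi$ for which $\kappa>0$.
\end{enumerate}
\end{theo}

\noindent To state the consequences, we define the periodic approximation $D_N$, for $N>2r+1$, by
$$
\xi\cdot D_N\xi=\inf_U\frac12\sum_{i=1}^d\Big\la c_i\big(\chi^{-1/2}\xi_i(\eta_0-\eta_{\ee_i})+\sigma_iU-U\big)^2\Big\ra .
$$
Here $U$ ranges over the translation invariant functions of a Bernoulli configuration of density $\rho$ on $(\Z/N\Z)^d$.

\begin{theo}\label{th:error}
In the setting of Theorem~\ref{th:main}, the following statements hold.
\begin{enumerate}
\item The corrector equation $\cL\phi=\fd$ has a solution $\phi\in\cH$.
\item For every $\ell\ge1$ there is a local function $f_\ell$, depending on the sites of a cube of side $2\ell+1$, such that $0\le\cI(f_\ell)-\xi\cdot D\xi\lesssim\ell^{2-2\beta}$.
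\item We have $|D_N-D|\lesssim N^{2-2\beta}$.
\item For $k\ge1$ and $\mu\le1/2$, with a constant depending also on $k$,
$$
|D_{\mu,k}-D|\lesssim\left|
\begin{array}{ll}
\mu^{2k}&\text{if }2k<\beta-1,\\
\mu^{2k}\ln\mu^{-1}&\text{if }2k=\beta-1,\\
\mu^{\beta-1}&\text{if }2k>\beta-1.
\end{array}\right.
$$
\end{enumerate}
\end{theo}

\section{The edge of the spectrum}\label{sec:edge}

\noindent We first prove a weighted estimate and a compactness lemma. We then state the recursion for the moments, and combine the three to analyze \eqref{eq:intro-rec}.

\subsection{Weighted estimates}

For $R\ge1$ and a constant $\delta\in(0,1]$ fixed in the next lemma, we set
$$
W_R(A)=\exp\Big(\delta|A|+\delta\frac{h(A)}R\Big),\qquad\tn u_R=\|W_Ru\|+R\|W_R\nabla u\| .
$$

\begin{lemma}\label{lem:weight}
There is $\delta>0$, depending only on $d,r,\Lambda$, such that the following holds for $R\ge1$ and $W=W_R$. First, $\|W^{\pm1}cF\|\lesssim\|W^{\pm1}F\|$ for every field $F$. Second, if $\mu\ge R^{-2}/2$, $Wg\in\cH$ and $u=\mu(\mu+\cL)^{-1}g$, then
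\begin{equation}\label{eq:weight}
\|Wu\|+\mu^{-1/2}\|W\nabla u\|\lesssim\|Wg\| .
\end{equation}
Moreover, for every $Z$ such that $W^{-1}\cN^{1/2}Z\in\cH$,
\begin{equation}\label{eq:test}
\mu\la Z,u-g\ra+(\nabla Z,c\nabla u)=0 .
\end{equation}
\end{lemma}

\begin{proof}
If $c_i(A,A')\ne0$ and $A$ meets $b_i$, then $\big||A|-|A'|\big|+|h(A)-h(A')|\lesssim1$. Each row of $c_i$ has at most $2^{|\Box|}$ nonzero entries. By Schur's test,
\begin{equation}\label{eq:conj}
\|W^{\pm1}cW^{\mp1}-c\|\lesssim\delta
\end{equation}
as operators on fields, with a constant independent of $\delta$. This proves the first claim.

To prove \eqref{eq:weight}, we replace $W$ by $\min(W,T)$, obtain a bound uniform in $T$, and let $T\to\infty$. The truncation preserves \eqref{eq:conj}. We have $\nabla(W^2u)=W(W\nabla u+\zeta)$, where
$$
|\zeta_i(A)|\lesssim\frac\delta R\,W(\sigma_iA)\,|u(\sigma_iA)|\,\one_{h(\sigma_iA)\ne h(A)} .
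$$
Consider an edge of the graph of classes along which $h$ changes. Call its ends $A^+$ and $A^-$, with $h(A^+)=h(A^-)+1$. A jump lowers $h$ only if it moves the unique extremal point in some coordinate direction. Hence a given class is the end $A^+$ of at most $2d$ such edges. Since $|u(A^-)|\le|u(A^+)|+|u(A^+)-u(A^-)|$, we obtain
$$
\|\zeta\|\lesssim\frac\delta R\big(\|Wu\|+\|W\nabla u\|\big).
$$
Testing the equation with $W^2u$ gives
$$
\mu\|Wu\|^2+\big(W\nabla u+\zeta,\,WcW^{-1}\,W\nabla u\big)=\mu\la Wu,Wg\ra .
$$
By \eqref{eq:conj}, for small $\delta$ the second term is at least $\frac1{2\Lambda}\|W\nabla u\|^2-C\delta^2R^{-2}\|Wu\|^2$. Taking $\delta$ smaller if necessary, we get \eqref{eq:weight}.

Finally, \eqref{eq:test} holds for finitely supported $Z$. It extends by density, since $\|W^{-1}\nabla Z\|\lesssim\|W^{-1}\cN^{1/2}Z\|$.
\end{proof}

\noindent We also need two inequalities which do not involve the rates. Let $\gap(A)$ be the smallest distance between two points of $A$.

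\begin{lemma}\label{lem:pair}
For every $v$ with $\cN v\in\cH$,
\begin{equation}\label{eq:trace}
\|\gap^{-1}v\|^2\lesssim\|\cN v\|\,\|\cN^{1/2}\nabla v\| .
\end{equation}
If $v$ is supported on sets with $n$ points, then for all $T\ge1$, with a constant independent of $n$,
\begin{equation}\label{eq:highdeg}
\|v\|^2\lesssim\frac{T^2}n\|\nabla v\|^2+\|\one_{h\ge T}\,v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $x\ne0$, let $w(x)^2=\sum_{A\supset\{0,x\}}v(A)^2$, with $w\ge0$. Then $\sum_xw(x)^2=\la v,\cN(\cN-1)v\ra$. For neighbors $x,y\ne0$, the transposition of $x$ and $y$ maps the sets containing $\{0,x\}$ onto those containing $\{0,y\}$. We apply the triangle inequality in $\ell^2$, and count the choices of the point placed at the origin. This gives
$$
\sum_{x\sim y,\ x,y\ne0}(w(x)-w(y))^2\lesssim\|\cN^{1/2}\nabla v\|^2 .
$$
Split $\Z^d\setminus\{0\}$ into half-lines parallel to $\ee_1$ along which $|x|$ increases. On each of them, $\sum|x|^{-2}\lesssim1$ and $\sup w^2\le2\|w\|_{\ell^2}\|w'\|_{\ell^2}$, where $w'$ is the discrete derivative. Since $\|\gap^{-1}v\|^2\le\sum_x|x|^{-2}w(x)^2$, this proves \eqref{eq:trace}.

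For \eqref{eq:highdeg}, compare $w(x)$ with its value $\lceil T\rceil$ steps further along the half-line. We get
$$
n(n-1)\|v\|^2\lesssim T^2n\|\nabla v\|^2+\sum_{|x|\ge T}w(x)^2 ,
$$
and the last sum is at most $n^2\|\one_{h\ge T}v\|^2$.
\end{proof}

\subsection{Moments}

\begin{defi}
A polynomial of \emph{type} $(n,q)$, with $n\ge2$ and $q\ge0$, is a polynomial $P(x_1,\dots,x_n)$ on $(\R^d)^n$ which is symmetric, translation invariant, and homogeneous of degree $q$. We view it as a function on sets with $n$ points, extended by zero to other sets. We set
$$
\beta_P=q+\frac{(n-1)d}2,\qquad m_R(P,u)=R^{-\beta_P}\la P,u\ra,\qquad\Delta_DP=\sum_{a=1}^n\nabla_{x_a}\cdot D\nabla_{x_a}P .
$$
\end{defi}

\noindent By the Cauchy--Schwarz inequality, $|m_R(P,u)|\lesssim\|W_Ru\|$. The polynomial $\Delta_DP$ is of type $(n,q-2)$. There is no nonzero polynomial of type $(n,1)$, and none of type $(2,q)$ with $q$ odd. We identify $(\R^d)^n/\R^d$ with $(\R^d)^{n-1}$ by setting $x_n=0$.

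\begin{lemma}\label{lem:compact}
Let $R_k\to\infty$, and let $v_k\in\cH$ satisfy $\sup_k\tn{v_k}_{R_k}<\infty$. Along a subsequence, there are symmetric functions $U_n$ on $(\R^d)^n/\R^d$, $n\ge2$, with $e^{\delta h}U_n\in L^2$, such that for every $P$ of type $(n,q)$
$$
m_{R_k}(P,v_k)\to\frac1{n!}\int PU_n ,
$$
and such that, for $\delta'\in\{0,\delta\}$,
$$
\|e^{\delta'\cN}v_k\|^2\to\sum_{n\ge2}\frac{e^{2\delta'n}}{n!}\int U_n^2 .
$$
The functions $U_n$ are determined by the limits of the moments.
\end{lemma}

\begin{proof}
We apply \eqref{eq:highdeg} with $T=KR_k$ to each degree of $e^{\delta\cN}v_k$. This bounds $\|\one_{\cN>n_0}e^{\delta\cN}v_k\|^2$ by a constant times $K^2/n_0+e^{-2\delta K}$, which can be made small uniformly in $k$. It is therefore enough to treat one value of $n$.

With a tuple $x\in(\Z^d)^n$ we associate a set $A(x)$ of $n$ points, obtained by moving each entry by at most $n$ steps. We require that nothing moves when the entries are distinct, that $A(x)$ does not depend on their order, and that it commutes with translations. If $x$ and $x'$ are neighboring tuples, then $A(x)$ and $A(x')$ are joined by a path of at most $C(n)$ jumps. Indeed, the two sets have the same number of points in each connected component of the $(n+1)$-neighborhood of the entries of $x$. Each edge of the graph of classes is used by at most $C(n)$ of these paths.

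Hence the functions $V_k(y)=R_k^{(n-1)d/2}v_k(A(\lfloor R_ky\rfloor,0))$ on $(\R^d)^{n-1}$ satisfy
$$
\|e^{\delta h}V_k\|_{L^2}\le C(n),\qquad\|V_k(\cdot+y)-V_k\|_{L^2}\le C(n)(|y|+R_k^{-1}).
$$
By the Kolmogorov--Riesz theorem, a subsequence converges in $L^2$ to a function $U_n$, which is symmetric. Tuples with a repeated entry fill a set whose measure tends to zero on compact sets, so they do not contribute in the limit. Every class corresponds to $n!$ of the other tuples. This gives the stated convergences.

Since $U_n$ is symmetric, its integrals against symmetric polynomials determine all its moments. These determine its Fourier transform, which is analytic in a strip.
\end{proof}

\noindent We shall use the following consequence. For every $\theta>0$, there are a finite family $\cP$ of polynomials and constants $C_\theta,R_\theta$ such that, for all $R\ge R_\theta$ and all $u$,
\begin{equation}\label{eq:finite}
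\|e^{\delta\cN}u\|\le\theta\,\tn u_R+C_\theta\sum_{P\in\cP}|m_R(P,u)| .
\end{equation}
To see this, let $(P_i)$ enumerate bases of all the types. If \eqref{eq:finite} fails, there are $R_k\ge k$ and $v_k$ with $\tn{v_k}_{R_k}=1$ and
$$
1\ge\|e^{\delta\cN}v_k\|>\theta+k\sum_{i\le k}|m_{R_k}(P_i,v_k)| .
$$
All the moments then tend to zero, so all the $U_n$ vanish. This contradicts $\|e^{\delta\cN}v_k\|>\theta$.

\medskip
\noindent The next lemma is the place where homogenization enters. Its proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:moment}
Let $R\ge1$, $\mu=R^{-2}$, $W_Rg\in\cH$ and $u=\mu(\mu+\cL)^{-1}g$. For every $P$ of type $(n,q)$,
\begin{equation}\label{eq:moment}
\big|m_R(P,u)-m_R(P,g)-m_R(\Delta_DP,u)\big|\lesssim\eps(R)\,\|W_Rg\| ,
\end{equation}
where $\eps(R):=s(R^{-1/4})+R^{-1/4}$. If $q=0$, the left-hand side vanishes.
\end{lemma}

\subsection{Decay of the dyadic approximations}

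We call $f\in\cH$ \emph{admissible} if it is finitely supported and $\sum_{[A]:|A|=n}f(A)=0$ for every $n$. We distinguish two cases.
\begin{itemize}
\item In the \emph{general case}, $f$ is admissible. We set $(n_*,q_*)=(2,2)$.
\item In the \emph{odd case}, the rates are also symmetric and $f(-A)=-f(A)$. We set $(n_*,q_*)=(3,3)$.
\end{itemize}
In both cases $\beta=q_*+(n_*-1)d/2$ agrees with \eqref{eq:beta}. The current $\fd$ is admissible by \eqref{eq:d-weak}, since $\nabla\one_{\cN=n}=0$. If the rates are symmetric, it is in the odd case.

Let $\mu_k=2^{-k}$, $R_k=2^{k/2}$ and $\eps_k=\eps(R_k)$. Given $k_0\ge0$, we define
\begin{equation}\label{eq:rec}
u_{k_0}=f,\qquad u_k=\mu_k(\mu_k+\cL)^{-1}u_{k-1}=\pi_{k-k_0}(\cL/\mu_k)f\quad(k>k_0).
\end{equation}
Up to a scalar factor, $u_k$ is the function denoted by $\fd_{\mu,j}$ in \cite{GM}, with $\mu=\mu_k$ and $j=k-k_0$. We set
$$
a_k=\|W_{R_k}u_k\|,\qquad m_k(P)=m_{R_k}(P,u_k).
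$$
The infinite product $\pi=\lim_j\pi_j$ is positive, and $\pi_j\ge\pi(1)$ on $[0,1]$. Hence
\begin{equation}\label{eq:edge-from-u}
e_f([0,\mu_k])\lesssim a_k^2 .
\end{equation}

\begin{prop}\label{prop:decay}
We have $\eps(R)\lesssim R^{-1/8}$. In both cases above, for all $k>k_0\ge0$,
$$
\tn{u_k}_{R_k}\lesssim(R_{k_0}/R_k)^\beta\,a_{k_0}.
$$
\end{prop}

\begin{proof}
We normalize $a_{k_0}=1$. The proof has four steps.

\step1 Proof that there are a finite family $\cP$ and an integer $k_1$, independent of $f$, $k_0$ and the rates, such that for $k>\max(k_0,k_1)$
\begin{equation}\label{eq:LY}
a_k\le2^{-1-\beta/2}a_{k-1}+C\sum_{P\in\cP}|m_k(P)| .
\end{equation}
Lemma~\ref{lem:weight} with $R=R_{k-1}$ and $\mu=\mu_k$ gives, for all $k>k_0$,
\begin{equation}\label{eq:crude}
\tn{u_k}_{R_k}\lesssim\tn{u_k}_{R_{k-1}}\lesssim a_{k-1}.
\end{equation}
We have $W_{R_k}\le e^{\delta K}e^{\delta\cN}$ where $h\le KR_k$, and $W_{R_k}\le e^{-\delta K/3}W_{R_{k-1}}$ elsewhere. Therefore
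$$
a_k\le Ce^{-\delta K/3}a_{k-1}+e^{\delta K}\|e^{\delta\cN}u_k\| .
$$
We choose $K$ large, and then apply \eqref{eq:finite} with $\theta$ small. In view of \eqref{eq:crude}, this proves \eqref{eq:LY}.

\step2 Estimate of the moments.

\noindent By Lemma~\ref{lem:moment},
\begin{equation}\label{eq:mrec}
m_k(P)=2^{-\beta_P/2}m_{k-1}(P)+m_k(\Delta_DP)+O(\eps_ka_{k-1}),
\end{equation}
with no error if $q=0$. Since $f$ is admissible, $m_k(P)=0$ for $q=0$. In the odd case, $\cL$ commutes with the reflection $A\mapsto-A$, so $m_k(P)=0$ for all even $q$. We call \emph{active} the nonzero polynomials not covered by these two statements. An active $P$ has $\beta_P\ge\beta\ge5/2$. Equality $\beta_P=\beta$ holds only for the type $(n_*,q_*)$, and then $m_k(\Delta_DP)=0$.

Let $(\alpha,\varrho)$ be either $(2,2^{-1/8})$ or $(\beta,1)$. Set $\tilde a_k=(R_k/R_{k_0})^\alpha a_k$ and $M_k(P)=(R_k/R_{k_0})^\alpha|m_k(P)|$. We claim that
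\begin{equation}\label{eq:H}
M_k(P)\lesssim H_k:=1+\sum_{k_0<i\le k}\varrho^{k-i}\eps_i\,\tilde a_{i-1}.
\end{equation}
We argue by induction on $q$, and need only consider active $P$. We have $M_{k_0}(P)\lesssim1$, and by \eqref{eq:mrec}
$$
M_k(P)\le t\,M_{k-1}(P)+M_k(\Delta_DP)+C\eps_k\tilde a_{k-1},\qquad t=2^{(\alpha-\beta_P)/2}.
$$
If $\alpha=\beta=\beta_P$, then $t=\varrho=1$ and the middle term vanishes, so \eqref{eq:H} follows by summation. In all other cases $t<\varrho$. The last two terms are then $O(H_k)$ by the induction hypothesis, and $\sum_{i\le k}t^{k-i}H_i\lesssim H_k$ because $H_i\le\varrho^{i-k}H_k$. This proves \eqref{eq:H}.

Together with \eqref{eq:LY}, this gives $\tilde a_k\le\frac12\tilde a_{k-1}+CH_k$ for $k>\max(k_0,k_1)$. Suppose that
\begin{equation}\label{eq:cond}
\lim_{k_2\to\infty}\ \sup_k\sum_{k_2<i\le k}\varrho^{k-i}\eps_i=0\qquad\text{uniformly in the rates}.
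\end{equation}
Fix $k_2\ge k_1$ such that $C$ times this supremum is at most $1/4$. By \eqref{eq:crude}, $\tilde a_k\lesssim1$ for $k\le k_2$. For larger $k$ we get $\tilde a_k\le\frac34\max_{i<k}\tilde a_i+C'$. Hence \eqref{eq:cond} implies $\sup_k\tilde a_k\lesssim1$.

\step3 A first bound on the edge.

\noindent By \eqref{eq:s} and dominated convergence, $s(\nu)$ decreases to $0$ as $\nu\downarrow0$. The rates with given $r$ and $\Lambda$ form a compact subset of a finite-dimensional space. If two families of rates are at uniform distance $t$, their quadratic forms differ by a factor $1+O(t)$. Hence $D$, $D_{\nu,1}$ and $s(\nu)$ are continuous functions of the rates. By Dini's theorem, $\eps_k\to0$ uniformly in the rates.

Thus \eqref{eq:cond} holds for $(\alpha,\varrho)=(2,2^{-1/8})$. We apply Step~2 to $f=\fd^j$ with $k_0=0$. By \eqref{eq:edge-from-u}, we obtain $e_{\fd^j}([0,\mu])\lesssim\mu^2$.

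\step4 Conclusion.

\noindent We insert this bound into \eqref{eq:s} and split the integral dyadically:
$$
s(\nu)^2\le\sum_j\Big(\int_{[0,\nu]}\frac{\dd e_{\fd^j}(\lambda)}\lambda+\nu^2\int_{(\nu,\infty)}\frac{\dd e_{\fd^j}(\lambda)}{\lambda^3}\Big)\lesssim\nu .
$$
Hence $\eps(R)\lesssim R^{-1/8}$, and $(\eps_k)$ is summable. Now \eqref{eq:cond} holds for $(\alpha,\varrho)=(\beta,1)$. Step~2 and \eqref{eq:crude} complete the proof.
\end{proof}

\subsection{Asymptotics of the spectral measure}

\begin{prop}\label{prop:asym}
Let $f$ and $k_0$ be as above. For every $P$ of type $(n_*,q_*)$, the limit $\mathsf b(P)=\lim_k\la P,u_k\ra$ exists. It is a continuous function of the rates (of the symmetric rates, in the odd case), and
\begin{equation}\label{eq:b}
|\mathsf b(P)-\la P,f\ra|\lesssim R_{k_0}^{\beta-1/8}a_{k_0}.
\end{equation}
Moreover, $\mu^{-\beta}e_f([0,\mu])$ has a finite limit as $\mu\to0$. This limit is positive if and only if $\mathsf b\not\equiv0$.
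\end{prop}

\begin{proof}
\step1 Convergence of the moments.

\noindent For $P$ of type $(n_*,q_*)$, \eqref{eq:mrec} and Proposition~\ref{prop:decay} give
$$
|\la P,u_k\ra-\la P,u_{k-1}\ra|\lesssim R_k^{-1/8}R_{k_0}^\beta a_{k_0}.
$$
Hence $\mathsf b(P)$ exists, the convergence is uniform in the rates, and \eqref{eq:b} holds. For fixed $k$, the element $u_k\in\cH$ depends continuously on the rates, and $a_k$ is uniformly bounded. So $\la P,u_k\ra$ is continuous in the rates, and so is $\mathsf b(P)$.

For the other active $P$ we have $\beta_P>\beta$. By \eqref{eq:mrec} and induction on $q$, the sequence $R_k^\beta m_k(P)$ has a limit $m_\infty(P)$ for every $P$, and
\begin{equation}\label{eq:fixed}
m_\infty(P)-m_\infty(\Delta_DP)=2^{(\beta-\beta_P)/2}m_\infty(P).
\end{equation}
The same induction shows that $m_\infty(P)=0$ unless $n=n_*$ and $q\ge q_*$.

\step2 Identification of the limit profile.

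\noindent By Proposition~\ref{prop:decay}, Lemma~\ref{lem:compact} applies to $R_k^\beta u_k$. By Step~1, all subsequences have the same limit, and its only possibly nonzero component is $U=U_{n_*}$. Let $\hat U(p)$ be the Fourier transform of $U$, defined for $p=(p_1,\dots,p_{n_*})$ with $\sum_ap_a=0$. Set $\lambda(p)=\sum_ap_a\cdot Dp_a$. The Taylor coefficients of $\hat U$ at $0$ are the moments of $U$. Since $\hat U$ is analytic, \eqref{eq:fixed} becomes
$$
(1+\lambda(p))\,\hat U(p)=2^{q_*/2}\,\hat U(p/\sqrt2).
$$
The Taylor series of $\hat U$ has no term of degree less than $q_*$. Let $Y(p)$ be its term of degree $q_*$, which vanishes if and only if $\mathsf b\equiv0$. Iterating the last identity gives
$$
\hat U(p)=Y(p)\,\pi(\lambda(p)).
$$

\step3 Convergence of the spectral measure.

\noindent For $l\ge0$, let $v_{k,l}=R_k^\beta(1+\cL/\mu_k)^{-l}u_k$. By Lemma~\ref{lem:weight}, $\sup_k\tn{v_{k,l}}_{R_k}<\infty$. By Lemmas~\ref{lem:compact} and~\ref{lem:moment}, and induction on $l$, the sequence $(v_{k,l})_k$ converges in the sense of Lemma~\ref{lem:compact} to the profile whose Fourier transform is $(1+\lambda(p))^{-l}\hat U(p)$.

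Define the measure $e^k$ by $e^k([0,x])=\mu_k^{-\beta}e_f([0,\mu_kx])$. The convergence of $\|v_{k,l}\|^2$ and Plancherel's formula give
$$
\int\frac{\pi_{k-k_0}(x)^2}{(1+x)^{2l}}\dd e^k(x)\ \longrightarrow\ \int\frac{\pi(x)^2}{(1+x)^{2l}}\dd e^\infty(x)\qquad\text{for all }l\ge0 .
$$
Here $e^\infty$ is the image under $p\mapsto\lambda(p)$ of a fixed positive multiple of $|Y(p)|^2\dd p$. By homogeneity, $e^\infty([0,x])=\kappa x^\beta$, with $\kappa>0$ if and only if $Y\ne0$.

Polynomials in $(1+x)^{-2}$ are dense in $C([0,\infty])$, and $\pi_j\to\pi>0$ locally uniformly. It follows that $e^k([0,x])\to\kappa x^\beta$ for every $x>0$. By monotonicity the convergence is uniform on $[1,2]$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We take $f=\fd$ and $k_0=0$. The claims on $e_\fd$ in (1) and (2) follow from \eqref{eq:edge-from-u} and Propositions~\ref{prop:decay} and~\ref{prop:asym}. The claims on $\cC$ follow from $\cC(t)=\int_0^\infty e^{-x}e_\fd([0,x/t])\dd x$ and dominated convergence. We prove (3) in two steps.

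\step1 Construction of a function with a nonzero amplitude for the rates $c_i\equiv1$.

\noindent Let $P=\sum_{a=1}^{n_*}\big((x_a-\bar x)\cdot\ee_1\big)^{q_*}$, where $\bar x$ is the barycenter. This is a nonzero polynomial of type $(n_*,q_*)$. For $R=R_{k_0}$, let
$$
f=(P-\bar P)\,\one_{\cN=n_*,\,h\le R},
$$
where $\bar P$ is the average of $P$ over the classes with $\cN=n_*$ and $h\le R$. Then $f$ is admissible. If $q_*=3$, then $\bar P=0$ and $f$ is odd. We have $\la P,f\ra=\|f\|^2$ and $a_{k_0}\lesssim\|f\|$. By Riemann sums, $\|f\|\gtrsim R^\beta$ for large $R$. Hence \eqref{eq:b} gives $\mathsf b(P)\ge(1-CR^{-1/8})\|f\|^2$. We fix $k_0$ so large that this is positive.

\step2 Realization of $f$ as a current.

\noindent The graph of classes with $n_*$ points is connected, and $f$ has sum zero. So $f$ is a finite linear combination of functions $\psi_A-\psi_{\sigma_iA}=\chi^{-1/2}\psi_{A\setminus\{0\}}(\eta_0-\eta_{\ee_i})$ with $A\cap b_i=\{0\}$. In other words,
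$$
f=\chi^{-1/2}\sum_ic_i'(\eta)(\eta_0-\eta_{\ee_i})\qquad\text{in }\cH,
$$
for local functions $c_i'$ which do not depend on $\eta_0$ and $\eta_{\ee_i}$. If $f$ is odd, the same identity holds with $c_i'(\eta_{\ee_i-\cdot})$ in place of $c'_i(\eta)$. By averaging, we may then assume that the $c'_i$ are symmetric.

Consider the rates $c_i=1+\theta c_i'$ with $\theta>0$ small, and take $\xi=(1,\dots,1)$. Since $\eta_0-\eta_{\ee_i}$ vanishes in $\cH$, the current is $\fd=\theta f$. We keep $f$ and $k_0$ fixed, and apply Proposition~\ref{prop:asym} with $\Lambda=2$ and $r$ large enough. By continuity, $\mathsf b(P)>0$ for small $\theta$. Hence $\kappa>0$.
\end{proof}

\section{Error estimates for the diffusion matrix}\label{sec:error}

\begin{proof}[Proof of Theorem~\ref{th:error}]
Statement (4) follows from \eqref{eq:Dmuk}, the bound $\pi_k(x)\lesssim(1+x)^{-k}$ and Theorem~\ref{th:main}, by splitting the integral dyadically; compare \cite[Section 3.3]{GM}. We prove the other statements in three steps. Let $u_k$ be given by \eqref{eq:intro-rec}.

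\step1 Proof of (1).

\noindent Set $\phi=\sum_{k\ge1}\mu_k^{-1}u_k$. The series converges in $\cH$ by Proposition~\ref{prop:decay}, since $\beta>2$. We have $\mu_k^{-1}\cL u_k=u_{k-1}-u_k$ and $u_k\to0$. Since $\cL$ is closed, $\cL\phi=\fd$. Proposition~\ref{prop:decay} also gives, for $\ell\ge1$,
\begin{equation}\label{eq:tails}
\begin{aligned}
\|\one_{h\ge\ell}\,e^{\delta\cN}\phi\|&\lesssim\sum_kR_k^{2-\beta}e^{-\delta\ell/R_k}\lesssim\ell^{2-\beta},\\
\|\one_{h\ge\ell}\,e^{\delta\cN}\nabla\phi\|&\lesssim\sum_kR_k^{1-\beta}e^{-\delta\ell/R_k}\lesssim\ell^{1-\beta}.
\end{aligned}
\end{equation}

\step2 Proof of (2).

\noindent We may assume that $\ell$ is a large integer. Let $\vartheta$ be the function of $h$ which equals $1$ for $h\le\ell$, vanishes for $h\ge2\ell$, and is affine in between. Then $f_\ell=\vartheta\phi$ is represented by a local function on a cube of side $2\ell+1$. Since $\phi$ minimizes $\cI$, \eqref{eq:tails} yields
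\begin{align*}
\cI(f_\ell)-\xi\cdot D\xi&=\cE(\phi-f_\ell,\phi-f_\ell)\\
&\lesssim\|\one_{h\ge\ell-1}\nabla\phi\|^2+\ell^{-2}\|\one_{h\ge\ell-1}\cN^{1/2}\phi\|^2\lesssim\ell^{2-2\beta}.
\end{align*}

\step3 Proof of (3).

\noindent We may assume that $N$ is large, and we take $\ell=\lfloor N/10\rfloor$. Functions and fields supported on sets with $h\le N/3$ can be viewed on the torus. This does not change their norms, if the squared norm of a translation invariant function $U$ on the torus is defined as $N^{-d}\la U^2\ra$. Nor does it change the action of $c$, of $\nabla$ or of its adjoint. We mark the scalar products on the torus by a subscript $N$. With $G=\omega+\nabla f_\ell$, completing the square gives
\begin{equation}\label{eq:torus}
\cI(f_\ell)-\xi\cdot D_N\xi=\sup_v\frac{(cG,\nabla v)_N^2}{(\nabla v,c\nabla v)_N}.
\end{equation}
The flux $J=c(\omega+\nabla\phi)$ is orthogonal to all gradients on $\Z^d$. Write $cG=\vartheta J+F$. Both terms are supported on sets with $h\le N/3$. Since $F=c\nabla(f_\ell-\phi)+(1-\vartheta)J$, we have $\|F\|\lesssim\ell^{1-\beta}$ by \eqref{eq:tails}.

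Define $g$ by $\la g,v\ra=(\vartheta J,\nabla v)$. Because $(J,\nabla(\vartheta v))=0$, only the commutator of $\nabla$ and $\vartheta$ contributes, so that
$$
\|g\|\lesssim\ell^{-1}\|\one_{h\ge\ell-1}\cN^{1/2}J\|\lesssim\ell^{-\beta}.
$$
On the torus, $g$ is a divergence, so it is orthogonal to the functions of the number of particles. The spectral gap of the simple exclusion process with any given nontrivial number of particles equals that of the random walk \cite{CLR}, which is of order $N^{-2}$. Hence $|\la g,v\ra_N|\lesssim N\|g\|\,\|\nabla v\|_N$. The right-hand side of \eqref{eq:torus} is therefore $O(N^{2-2\beta})$, and (3) follows from (2).
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:moment}}\label{app}

\noindent If $q=0$, the claim is \eqref{eq:test} with $Z=P$. We assume from now on that $q\ge2$, and set
$$
W=W_R,\qquad a=\|Wg\|,\qquad\Theta=R^{\beta_P-1}.
$$
By Lemma~\ref{lem:weight}, $\|Wu\|\lesssim a$ and $\|W\nabla u\|\lesssim a/R$. We have to prove that
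\begin{equation}\label{eq:goal}
\big|\mu\la P,u-g\ra-\la\Delta_DP,u\ra\big|\lesssim\eps(R)\,\Theta\,\frac aR .
\end{equation}

\medskip
\noindent Let $\nu=R^{-1/4}$, $\phi^j=(\nu+\cL)^{-1}\fd^j$ and $G^j=\omega^j+\nabla\phi^j$. We separate singletons from larger sets in the antisymmetric field $cG^j$:
$$
cG^j=\sum_lD^\nu_{lj}\,\omega^l+S^j,\qquad D^\nu_{lj}=(\omega^l,cG^j),
$$
where $S^j$ is supported on sets with at least two points. The matrix $D^\nu$ is symmetric, and $\xi\cdot(D^\nu-D)\xi=\int\nu\lambda^{-1}(\nu+\lambda)^{-1}\dd e_\fd$. By \eqref{eq:d-weak}, $(S^j,\nabla v)=-\nu\la\phi^j,v\ra$ for every $v$ in the form domain. The Cauchy--Schwarz inequality and \eqref{eq:s} thus give
\begin{equation}\label{eq:syst}
|D^\nu-D|\lesssim s(\nu),\qquad|(S^j,\nabla v)|\lesssim s(\nu)\|\nabla v\| .
\end{equation}
Lemma~\ref{lem:weight}, applied at the scale $\nu^{-1/2}$ with the datum $\fd^j/\nu$, gives
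\begin{equation}\label{eq:phibound}
\|\cN^{1/2}\phi^j\|+\|(1+h)\nabla\phi^j\|+\|(1+h)S^j\|\lesssim\nu^{-1}=R^{1/4}.
\end{equation}

\medskip
\noindent Below, $B$ always has $n-1$ points, $X$ is a nonempty set disjoint from $B$, and $z_X\in\R^d$ is the barycenter of $X$. We let $Q_j(z;B)$ be the derivative of $P(z,B)$ with respect to the $j$-th coordinate of $z\in\R^d$. We shall use three elementary facts, in which $A=X\cup B$.
\begin{itemize}
\item[(a)] If all its arguments are within distance $1$ of the convex hull of $A$, then $Q_j$ is $O(R^{q-1}W(A)^{1/4})$ and its first derivatives are $O(R^{q-2}W(A)^{1/4})$.
\item[(b)] For fixed $X$, we have $\sum_BW(A)^{-1/4}\lesssim R^{(n-1)d}$. If $B$ is required to meet $\Box$, the bound improves to $R^{(n-2)d}$.
\item[(c)] Any fixed power of $|A|$ is $O(W(A)^{1/4})$. In particular, so is the number of decompositions $A=X\cup B$.
\end{itemize}
If $E(A)=\sum_{B\subset A}k(A\setminus B,B)$, then (c) and the Cauchy--Schwarz inequality give
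\begin{equation}\label{eq:CS}
|A|\,W(A)^{-2}E(A)^2\lesssim\sum_{B\subset A}W(A)^{-1}k(A\setminus B,B)^2 .
\end{equation}

\medskip
\noindent We correct $P$ by the translation invariant function
$$
Z(A)=\sum_j\sum_{B\subset A}\phi^j(A\setminus B)\,Q_j(z_{A\setminus B};B).
$$
For an antisymmetric field $F$, we define the antisymmetric field
$$
(F\otimes Q_j)_i(A)=\sum_{B\subset A\setminus\Box}F_i(A\setminus B)\,Q_j(0;B).
$$
Since $c$ acts only inside $\Box$, we have the exact identity $c(F\otimes Q_j)=(cF)\otimes Q_j$. The proof of \eqref{eq:goal} has four steps.

\step1 Proof of
\begin{equation}\label{eq:A1}
\|W^{-1}\cN^{1/2}Z\|\lesssim R^{1/4}\Theta,\qquad
\Big\|W^{-1}\Big(\nabla(P+Z)-\sum_jG^j\otimes Q_j\Big)\Big\|\lesssim R^{-1/4}\Theta .
\end{equation}
The first bound follows from \eqref{eq:CS}, (a), (b) and \eqref{eq:phibound}. For the second, by antisymmetry it suffices to consider sets with $A\cap b_i=\{0\}$.

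If $A=\{0\}\cup B$, then $\nabla_iP(A)=Q_i(0;B)+O(R^{q-2}W^{1/4})$. On the other hand, $\sum_j(\omega^j\otimes Q_j)_i(A)$ equals $Q_i(0;B)$ if $B\cap\Box=\emptyset$, and vanishes otherwise. By (b), the difference has weighted norm $O((R^{-1}+R^{-d/2})\Theta)$.

Next, $\nabla_iZ(A)$ is the sum over $j$ and over the decompositions $A=X\cup B$ of
$$
\phi^j(\sigma_iX)\,Q_j(z_{\sigma_iX};\sigma_iB)-\phi^j(X)\,Q_j(z_X;B).
$$
If $0\in B$, then $\sigma_iX=X$ and this term is $O(|\phi^j(X)|R^{q-2}W^{1/4})$. The sum over pairs $(X,B)$ with $0\in B$ is $n-1$ times the sum over $[X]$ and $B$. So these terms have weighted norm $O(R^{1/4}R^{-1}\Theta)$.

If $0\in X$, then $\sigma_iB=B$, $|z_X|\le h(X)$ and $|z_{\sigma_iX}-z_X|\le1$. The term equals
$$
\nabla_i\phi^j(X)\,Q_j(0;B)+O\Big(\big(h(X)|\nabla_i\phi^j(X)|+|\phi^j(\sigma_iX)|\big)R^{q-2}W^{1/4}\Big).
$$
By \eqref{eq:CS}, (b) and \eqref{eq:phibound}, the remainders again have weighted norm $O(R^{1/4}R^{-1}\Theta)$. The main terms with $B\cap\Box=\emptyset$ add up to $\sum_j\nabla\phi^j\otimes Q_j$. The other main terms have weighted norm $O(R^{1/4}R^{-d/2}\Theta)$. Since $d\ge1$, this proves \eqref{eq:A1}.

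\step2 Proof of
\begin{equation}\label{eq:A2}
\Big|\mu\la P,u-g\ra+\sum_{l,j}D^\nu_{lj}(\omega^l\otimes Q_j,\nabla u)+\sum_j(S^j\otimes Q_j,\nabla u)\Big|\lesssim R^{-1/4}\Theta\,\frac aR .
\end{equation}
We apply \eqref{eq:test} to $P+Z$. By \eqref{eq:A1}, $\mu|\la Z,u-g\ra|\lesssim R^{-2}R^{1/4}\Theta a$. By \eqref{eq:A1} and Lemma~\ref{lem:weight}, we may replace $\nabla(P+Z)$ by $\sum_jG^j\otimes Q_j$ at the cost of the right-hand side of \eqref{eq:A2}. It remains to use $c(G^j\otimes Q_j)=(cG^j)\otimes Q_j$.

\step3 Proof of
\begin{equation}\label{eq:A3}
\Big|\sum_{l,j}D^\nu_{lj}(\omega^l\otimes Q_j,\nabla u)+\la\Delta_DP,u\ra\Big|\lesssim\big(s(\nu)+R^{-1/2}\big)\Theta\,\frac aR .
\end{equation}
By definition,
$$
(\omega^l\otimes Q_j,\nabla u)=\sum_{B\cap\Box=\emptyset}Q_j(0;B)\big(u(\{\ee_l\}\cup B)-u(\{0\}\cup B)\big).
$$
By (b), extending the sum to all $B$ disjoint from $b_l$ costs $O(R^{-d/2}\Theta a/R)$. After a summation by parts, the extended sum becomes
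$$
\sum_{[A]:|A|=n}u(A)\sum_{x\in A}\Big(\one_{x-\ee_l\notin A}\,Q_j(x-\ee_l;A\setminus\{x\})-\one_{x+\ee_l\notin A}\,Q_j(x;A\setminus\{x\})\Big).
$$
Without the indicators, the inner sum would be $-\sum_{b=1}^n\partial_{x_{b,l}}\partial_{x_{b,j}}P(A)+O(R^{q-3}W^{1/4})$, with no remainder if $q=2$. The remainder contributes $O(R^{-1}\Theta a/R)$.

The terms removed by the indicators come in pairs, one pair for each $x,y\in A$ with $y=x+\ee_l$. The sum of such a pair is
$$
Q_j(x;A\setminus\{y\})-Q_j(x;A\setminus\{x\})=O(R^{q-2}W^{1/4}),
$$
because the two sets differ by moving one point by one step. These terms are supported on sets which contain two neighbors. By (b), they contribute $O(R^{-d/2}\Theta a/R)$. Finally, by \eqref{eq:syst}, replacing $D^\nu$ by $D$ costs $O(s(\nu)\Theta a/R)$. This proves \eqref{eq:A3}.

\step4 Proof of
\begin{equation}\label{eq:A4}
|(S^j\otimes Q_j,\nabla u)|\lesssim\big(s(\nu)+R^{-1/4}\big)\Theta\,\frac aR .
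\end{equation}
We drop the index $j$. For $|X|\ge2$, define the translation invariant function
$$
V(X)=\sum_{B\cap X=\emptyset}Q(z_X;B)\,u(X\cup B).
$$
The Cauchy--Schwarz inequality and (a)--(c) give $\|V\|\lesssim\Theta a$. If $X\cap b_i=\{0\}$, the change of variables $B\mapsto\sigma_iB$ in $V(\sigma_iX)$ gives $\nabla_iV(X)=F'_i(X)+F''_i(X)$, where
\begin{align*}
F'_i(X)&=\sum_{B\cap X=\emptyset}Q(z_X;B)\,\nabla_iu(X\cup B),\\
F''_i(X)&=\sum_{B\cap X=\emptyset}\big(Q(z_{\sigma_iX};\sigma_iB)-Q(z_X;B)\big)\,u(\sigma_i(X\cup B)).
\end{align*}
We extend $F'$ and $F''$ by antisymmetry. The bracket in $F''$ is $O(R^{q-2}W^{1/4})$. As for $V$, we obtain $\|F'\|+\|F''\|\lesssim\Theta a/R$. Hence $V$ is in the form domain, and by \eqref{eq:syst}
\begin{equation}\label{eq:A5}
|(S,F')+(S,F'')|=|(S,\nabla V)|\lesssim s(\nu)\,\Theta\,\frac aR .
\end{equation}

The quantity $(S\otimes Q,\nabla u)$ is obtained from $(S,F')$ by replacing $Q(z_X;B)$ with $Q(0;B)$, and by removing the sets $B$ which meet $\Box$. By (a)--(c) and \eqref{eq:phibound},
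\begin{equation}\label{eq:A6}
|(S\otimes Q,\nabla u)-(S,F')|\lesssim\big(R^{-1}\|hS\|+R^{-d/2}\|S\|\big)\Theta\,\frac aR\lesssim R^{-1/4}\Theta\,\frac aR .
\end{equation}

It remains to estimate $(S,F'')$. Since $|X|\ge2$, we have $\gap(\sigma_i(X\cup B))\lesssim1+h(X)$. We apply the Cauchy--Schwarz inequality to the sum over $(i,X,B)$, with the weights $(1+h(X))^{\pm1}$, and use (b) and (c). This gives
$$
|(S,F'')|\lesssim\frac\Theta R\,\|(1+h)S\|\,\|\gap^{-1}W^{1/2}u\| .
$$
The function $v=W^{1/2}u$ satisfies $|\nabla_iv|\lesssim W^{1/2}(|\nabla_iu|+R^{-1}|u|)$. By (c), $\|\cN v\|\lesssim a$ and $\|\cN^{1/2}\nabla v\|\lesssim a/R$. So \eqref{eq:trace} yields $\|\gap^{-1}v\|\lesssim R^{-1/2}a$, and by \eqref{eq:phibound}
$$
|(S,F'')|\lesssim R^{-1/4}\Theta\,\frac aR .
$$
Together with \eqref{eq:A5} and \eqref{eq:A6}, this proves \eqref{eq:A4}.

\medskip
\noindent Combining \eqref{eq:A2}, \eqref{eq:A3} and \eqref{eq:A4} gives \eqref{eq:goal}. \qed

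\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).

\bibitem{vB} H.~van Beijeren. Mode-coupling theory for purely diffusive systems. \emph{J. Stat. Phys.} 35 (1984).

\bibitem{BZ} L.~Bertini and B.~Zegarlinski. Coercive inequalities for Kawasaki dynamics: the product case. \emph{Markov Process. Related Fields} 5 (1999).

\bibitem{BKL} J.~Bricmont, A.~Kupiainen and G.~Lin. Renormalization group and asymptotics of solutions of nonlinear parabolic equations. \emph{Comm. Pure Appl. Math.} 47 (1994).

\bibitem{CLR} P.~Caputo, T.~M.~Liggett and T.~Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{FGW} T.~Funaki, C.~Gu and H.~Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

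\bibitem{FUY} T.~Funaki, K.~Uchiyama and H.-T.~Yau. Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In \emph{Nonlinear Stochastic PDEs}, IMA Vol. Math. Appl. 77, Springer, 1996.

\bibitem{GW} Th.~Gallay and C.~E.~Wayne. Invariant manifolds and the long-time asymptotics of the Navier--Stokes and vorticity equations on $\R^2$. \emph{Arch. Ration. Mech. Anal.} 163 (2002).

\bibitem{GGM} A.~Giunti, C.~Gu and J.-C.~Mourrat. Quantitative homogenization of interacting particle systems. \emph{Ann. Probab.} 50 (2022).

\bibitem{GM} A.~Gloria and J.-C.~Mourrat. Spectral measure and approximation of homogenized coefficients. \emph{Probab. Theory Related Fields} 154 (2012).

\bibitem{GNO} A.~Gloria, S.~Neukamm and F.~Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. \emph{Invent. Math.} 199 (2015).

\bibitem{GY} C.~Gu and L.~Yang. Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes. arXiv:2509.20797.

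\bibitem{GYZ} C.~Gu, L.~Yang and L.~Zhao. Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442.

\bibitem{JLQY} E.~Janvresse, C.~Landim, J.~Quastel and H.-T.~Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \emph{Ann. Probab.} 27 (1999).

\bibitem{LOV} C.~Landim, S.~Olla and S.~R.~S.~Varadhan. Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process. \emph{Ann. Probab.} 30 (2002).

\bibitem{LY} C.~Landim and H.-T.~Yau. Fluctuation-dissipation equation of asymmetric simple exclusion processes. \emph{Probab. Theory Related Fields} 108 (1997).

\bibitem{Qu} J.~Quastel. Diffusion of color in the simple exclusion process. \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics II}. Academic Press, 1975.

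\bibitem{Sp} H.~Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.

\bibitem{Va} S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions II. In \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. Ser. 283, 1993.

\end{thebibliography}

\end{document}
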